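\documentclass[11pt]{amsart}
\usepackage{fullpage, amssymb, mathtools, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1:}\ }
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\calA}{\mathcal A}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}

\subjclass[2020]{14K10, 14D07, 11G50, 11H56}

\title{Heights of Abelian Varieties over Function Fields and Almost Isometries of Lattices}
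\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-isotrivial abelian variety of dimension $g$ over the function field of a complex curve has stable Faltings height at least $\exp(-C\log^4(2g))$, where $C$ is an absolute constant. There is no hypothesis on the base curve, the polarization or the bad fibers. The general bound known before comes from the denominator of the height and is exponentially small in $g$. Our estimate also bounds the degree of every curve in the Satake compactification of $A_g$. The main technical step is to show that a shortest vector of a lattice has finite orbit under any automorphism that is close enough to being an isometry. Whether there is a lower bound independent of $g$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

The degree of the Hodge bundle is the basic measure of how much a family of abelian varieties varies. Let $B$ be a smooth connected projective curve and $A$ an abelian variety of dimension $g$ over $\C(B)$. Choose a finite cover $B' \to B$ over which $A$ extends to a semi-abelian scheme $\calA'$, and let $\omega_{\calA'}$ be the determinant of its Hodge bundle. The \emph{stable Faltings height} of $A$ is
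$$
h(A) = \frac{\deg \omega_{\calA'}}{\deg(B'/B)}.
$$
This rational number is positive exactly when $A$ is not isotrivial. How small can it be?

For elliptic curves the answer is $1/12$, since $12h(A)$ is the degree of the $j$-map. For Jacobians the height is the modular invariant $\lambda$ of a fibered surface, and the problem of bounding it from below was studied by Liu and Tan \cite{LT22}. The minimum is $1/60$ in genus two \cite{LT22} and in genus three \cite{LW26}.

In arbitrary dimension one can bound the denominator. The fractional part of $h(A)$ is a sum of local terms determined by eigenvalues of the local monodromies, so the denominator divides
$$
\mathrm{lcm}\{m : \varphi(m) \le 2g\} = e^{(2+o(1))g}.
$$
To our knowledge, the resulting exponentially small bound is the best one available for all abelian varieties. It leaves open the possibility that many fractions with coprime denominators almost cancel. In this paper we show that the cancellation is very limited.

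\begin{theorem}[see Section \ref{sec:bound}]\label{thm:main}
There is an absolute constant $C$ such that every non-isotrivial abelian variety $A$ of dimension $g$ over the function field of a complex curve satisfies
$$
h(A) \ge \exp\big(-C \log^4(2g)\big).
$$
\end{theorem}

One may hope for a lower bound that does not depend on $g$ at all. We do not prove this, nor do we prove a polynomial bound.

Up to a constant, $h(A)$ is the area of $B$ in the metric pulled back from Siegel space. A surface of small area is close to a graph, in the sense that it can be covered by small open sets with no triple intersections. The following vanishing theorem reduces the problem to controlling the monodromy on these sets.

\begin{theorem}[see Section \ref{sec:vanishing}]\label{thm:vanishing}
Let $A$ extend to a polarized abelian scheme over a dense Zariski open set $U \subset B$. Suppose that $B$ has a finite cover by analytically open sets $W_i$ such that
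\begin{enumerate}
\item no point lies in three of the $W_i$, and
\item the monodromy group of $A$ on each component of each $W_i \cap U$ is virtually solvable.
\end{enumerate}
Then $h(A) = 0$.
\end{theorem}

The monodromy along a short loop is an integer matrix that almost preserves the Hodge norm. We therefore need a Margulis lemma for $\GL_n(\Z)$ with good dependence on $n$. For a linear automorphism $\gamma$ of a Euclidean space, put
$$
|\gamma| = \log \max\big(\|\gamma\|, \|\gamma^{-1}\|\big),
$$
where $\|\cdot\|$ is the operator norm. Note that $|\gamma\gamma'| \le |\gamma| + |\gamma'|$.

\begin{theorem}[see Section \ref{sec:groups}]\label{thm:margulis}
There is an absolute constant $C_0$ with the following property. For every $n \ge 2$ and every Euclidean norm on $\R^n$, the elements $\gamma \in \GL_n(\Z)$ with $|\gamma| \le \exp(-C_0 \log^4 n)$ generate a virtually solvable group.
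\end{theorem}

The proof alternates commutators and powers, and halves the rank of $\gamma - 1$ at each stage. The exponents involved can be as large as $e^{\sqrt n}$. This does no harm for elements of finite order, all of whose powers stay close to isometries. The main difficulty is that an almost isometry may have a tiny unipotent part, which such a power would magnify. We exclude this by showing that the unipotent part fixes all sufficiently short lattice vectors (Theorem \ref{thm:shortest}).

\subsection{An example}
Theorem \ref{thm:main} cannot be proved by bounding denominators. For an odd prime $p$, let $J_p$ be the Jacobian of
$$
y^2 = x^p - x + t
$$
over $\C(t)$. The fibers over the affine line are at worst nodal, and there the forms $x^{j-1}dx/y$ with $1 \le j \le (p-1)/2$ are a frame of the Hodge bundle. The substitution $x = t^{1/p}X$, $y = t^{1/2}Y$ gives good reduction at infinity, where the $j$th form vanishes to order $1/2 - j/p$. Hence
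$$
h(J_p) = \frac{(p-1)^2}{8p}.
$$
The product of the $J_p$ over all odd primes $p \le P$ has dimension $g \sim P^2/(4\log P)$. All of these primes divide the denominator of its height, which is therefore at least $\exp\big((1+o(1))\sqrt{2g\log g}\big)$.

\subsection{Applications and further work}
Let $A_g^*$ be the Satake compactification of the coarse moduli space of principally polarized abelian varieties, and let $\lambda$ be its Hodge class.

\begin{cor}\label{cor:satake}
Every irreducible curve $Z \subset A_g^*$ satisfies $\lambda \cdot Z \ge \exp(-C\log^4(2g))$.
\end{cor}

We also obtain a bound of Hurwitz type for the symmetries of a family.

\begin{cor}\label{cor:hurwitz}
Let $\calA' \to B'$ be a semi-abelian scheme over a smooth connected projective curve, whose generic fiber is a non-isotrivial abelian variety of dimension $g$. If a finite group $G$ acts faithfully on $B'$ and the action lifts to the group scheme $\calA'$, then
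$$
\#G \le \exp\big(C\log^4(2g)\big) \cdot \deg \omega_{\calA'}.
$$
\end{cor}

The lower bound we obtain is a constant times the square of the threshold in Theorem \ref{thm:margulis}, so any improvement of that threshold improves Theorem \ref{thm:main}. It would also be interesting to treat variations of Hodge structure of higher weight. Theorem \ref{thm:margulis} applies to them, but our proof of Theorem \ref{thm:vanishing} does not.

\subsection{Previous results}
Besides the sharp bounds in genus two and three, the genus-independent bound $\kappa \ge 1/15$ is known for hyperelliptic fibrations; see the introduction of \cite{LW26}. Bounding denominators by eigenvalues of monodromy is the method of Fujino and Mori \cite{FM00} for the moduli part of the canonical bundle formula. Hwang and To \cite{HT02} bound volumes of subvarieties of Hermitian locally symmetric spaces in terms of the injectivity radius, which in our setting is zero.

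The idea of combining small volume, a Margulis lemma and amenable covers is due to Gromov \cite{Gro82}. Theorem \ref{thm:vanishing} is a version of his vanishing theorem for the bounded K\"ahler class \cite{DT87}. It is close to the additivity of the Toledo invariant proved by Burger, Iozzi and Wienhard \cite{BIW10}. We give a direct proof in order to treat the bad fibers.

For matrices of a fixed size, Margulis lemmas that are uniform over all number fields follow from Breuillard's height gap theorem \cite{Bre11, FHR22}. Our concern is the dependence on the size. For a single matrix this is the Schinzel--Zassenhaus problem \cite{Dob78, Dim19}, and we use Dobrowolski's congruence argument. Raising an element to a power to shrink its support is a technique from the study of diameters of finite groups \cite{BLS87, BY17}. We combine it with a linear form of the escape lemma of Eskin, Mozes and Oh \cite{EMO05}.

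All varieties are over $\C$, except for the algebraic groups in Section \ref{sec:groups}.

\subsection{Outline}
\begin{itemize}
\item[Sec.\ 2] We express the height as an area and recall Guth's theorem on Urysohn width.
\item[Sec.\ 3] We study a single almost isometry of a lattice.
\item[Sec.\ 4] We prove the Margulis lemma.
\item[Sec.\ 5] We prove the vanishing theorem.
\item[Sec.\ 6] We deduce the lower bound and its corollaries.
\end{itemize}

\section{Siegel space, heights, and width}\label{sec:prelim}

We use the convention $d^c = \frac{i}{4\pi}(\bar\partial - \partial)$.

\subsection{Siegel space}
Let $\HH_g$ be the convex set of symmetric complex $g \times g$ matrices $\tau$ with $Y = \operatorname{Im}\tau > 0$. It parametrizes the complex structures on $\R^{2g}$ that are polarized by the standard symplectic form. The Hodge norm of $v = (x,y) \in \R^g \oplus \R^g$ is given by
\begin{equation}\label{eq:norm}
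\|v\|_\tau^2 = (x + \tau y)^*\, Y^{-1} (x + \tau y).
\end{equation}
The group $\Sp_{2g}(\R)$ acts transitively and holomorphically on $\HH_g$, with $\|\gamma v\|_{\gamma\tau} = \|v\|_\tau$. It preserves
$$
ds^2 = \tr(Y^{-1}d\tau\, Y^{-1} d\bar\tau) \qquad \text{and} \qquad \theta = -dd^c \log\det Y,
$$
and $4\pi\theta$ is the K\"ahler form of $ds^2$. Differentiating \eqref{eq:norm} at $\tau = iI$ and using invariance gives
\begin{equation}\label{eq:lipschitz}
\big|\, d \log \|v\|_\tau^2\, \big| \le ds \qquad \text{for all } v \ne 0.
\end{equation}

\subsection{The height as an area}
Let $A$ extend to a polarized abelian scheme over a dense Zariski open set $U \subset B$. We call the points of $B \setminus U$ \textbf{punctures}. A symplectic basis of the first real homology of a fiber gives a monodromy representation $\pi_1(U) \to \Sp_{2g}(\R)$, which preserves a lattice, and an equivariant holomorphic period map $\widetilde U \to \HH_g$. The pullbacks of $ds^2$ and $\theta$ descend to $U$, and we keep the same names for them.

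The form $\theta$ is the Chern form of the Hodge metric. On a semistable model this metric has logarithmic singularities and its Chern form computes the degree; see \cite[Chapter V]{FC90} and \cite{Mum77}. Thus
\begin{equation}\label{eq:area}
h(A) = \int_U \theta = \frac{1}{4\pi}\operatorname{Area}(U, ds^2).
\end{equation}
In particular, $h(A) = 0$ only if the period map is constant, that is, only if $A$ is isotrivial.

\begin{lemma}\label{lem:circles}
Every neighborhood of a puncture contains coordinate circles around it of arbitrarily small $ds$-length.
\end{lemma}

\begin{proof}
Let $\ell(r)$ be the length of the circle of radius $r$. By Cauchy--Schwarz, $\int \ell(r)^2\, dr/r$ is at most $2\pi$ times the area, which is finite.
\end{proof}

\subsection{Urysohn width}

\begin{theorem}[Guth \cite{Gut17}]\label{thm:guth}
There is an absolute constant $c$ with the following property. Every closed connected Riemannian surface of area $a$ has a finite open cover by sets of diameter less than $c\sqrt a$, such that no point lies in three of the sets.
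\end{theorem}

Guth's theorem gives a continuous map to a graph whose fibers have diameter $O(\sqrt a)$. The cover consists of the preimages of the open stars in a fine subdivision of the graph.

\section{Almost isometries of a lattice}\label{sec:single}

In this section $\Lambda$ is a lattice in a Euclidean space of dimension $N \ge 2$, and $\lambda_1$ is the length of a shortest nonzero vector. We put
$$
R = 2N^2, \qquad L = \log R > 2.
$$
A positive integer $m \le R$ has at most $2L$ prime factors. For $\gamma \in \GL(\Lambda)$ we write $\gamma = \gamma_s\gamma_u$ for the Jordan decomposition over $\Q$.

\subsection{Eigenvalues and powers}

\begin{lemma}\label{lem:powers}
Let $\gamma \in \GL(\Lambda)$ satisfy $|\gamma| \le \delta \le N^{-12}$. Then:
\begin{enumerate}
\item every eigenvalue of $\gamma$ is a root of unity of order at most $R$;
\item $|\gamma_s^k| \le N^{12}\delta$ for all $k \in \Z$, and $\|\gamma - \gamma_s\| \le N^{12}\delta$.
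\end{enumerate}
\end{lemma}

\begin{proof}
(1) We follow \cite{Dob78}. Choose a prime $p$ with $6N < p < 12N$. For $1 \le k \le N$, the integers $\tr \gamma^k$ and $\tr \gamma^{kp}$ are congruent modulo $p$ and have absolute value less than $3N$. They are therefore equal, so $\gamma$ and $\gamma^p$ have the same characteristic polynomial. Hence the eigenvalues are roots of unity. If one has order $m$, then $\sqrt{m/2} \le \varphi(m) \le N$.

(2) Let $u$ be the orthogonal factor in the polar decomposition of $\gamma$, so that $\|\gamma - u\| \le 2\delta$. Since $u$ is normal, every matrix on the segment from $u$ to $\gamma$ has its eigenvalues in the discs of radius $2\delta$ around the eigenvalues of $u$. By continuity, each component of the union of these discs contains an eigenvalue of $\gamma$. So every eigenvalue of $u$ is within $4N\delta$ of an eigenvalue of $\gamma$.

Put $\rho = R^{-2}$. Then $4N\delta \le \rho/2$, and by (1) distinct eigenvalues of $\gamma$ are at least $4\rho$ apart. For $x$ on the circle of radius $\rho$ around an eigenvalue $\zeta$ of $\gamma$, we get
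$$
\|(x-u)^{-1}\| \le 2/\rho, \qquad \|(x-\gamma)^{-1}\| \le 4/\rho, \qquad \|(x-\gamma)^{-1} - (x-u)^{-1}\| \le 16\delta/\rho^2.
$$
The spectral projectors $\pi_\zeta$ of $\gamma$ and $\pi'_\zeta$ of $u$ defined by this circle thus differ by at most $16\delta/\rho = 64N^4\delta$. The $\pi'_\zeta$ are mutually orthogonal and sum to the identity. Hence $\gamma_s^k = \sum \zeta^k\pi_\zeta$ is within $64N^5\delta$ of the unitary operator $\sum \zeta^k \pi'_\zeta$. This gives the first bound. Taking $k = 1$, we also get
\[
\|\gamma - \gamma_s\| \le 2\delta + 4N\delta + 64N^5\delta \le N^{12}\delta. \qedhere
\]
\end{proof}

\subsection{Shortest vectors are periodic}

\begin{theorem}\label{thm:shortest}
There is an absolute constant $C_1$ with the following property. If $\gamma \in \GL(\Lambda)$ satisfies $|\gamma| \le \exp(-C_1\log^4 N)$, then every $z \in \Lambda$ with $\|z\| \le 2\lambda_1$ has finite orbit under $\gamma$.
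\end{theorem}

The idea is that a tiny unipotent part forces many primes to occur in the orders of the eigenvalues. Some set of these primes then accounts for very little of the norm of $z$, and we use it to build a lattice vector that is too short.

\begin{proof}
We may assume $z \neq 0$. Put
$$
D = 1000L^2, \qquad T = 64DL^2.
$$
We take $C_1$ large enough that Lemma \ref{lem:powers} applies. Average the inner product over the finite group generated by $\gamma_s$. For large $C_1$, this changes norms by a factor of at most $1.2$. After rescaling, we may therefore assume that
\begin{itemize}
\item $\gamma_s$ is an isometry, and $X = \gamma - \gamma_s$ satisfies $\|X\| \le e^{-T}$;
\item $\|z\| = 1$, and every nonzero vector of $\Lambda$ has norm at least $1/3$.
\end{itemize}

From now on we work in $V = \Q[\gamma]z$, with the lattice $\Lambda' = \Z[\gamma]z$. Let $f = \prod_{m \le R} \Phi_m^{\nu(m)}$ be the minimal polynomial of $\gamma$ on $V$, where $\Phi_m$ is the cyclotomic polynomial. The primary decomposition $V = \bigoplus V_m$ is orthogonal. Write $z = \sum z_m$, so that $z_m \ne 0$ exactly when $\nu(m) \ge 1$. For a squarefree integer $d \ge 1$, define
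$$
J(d) = \max_{d \mid m} \nu(m), \qquad w(d) = \sum_{d \mid m} \|z_m\|^2,
$$
with $\nu(m) = 0$ for $m > R$. We must show that $J(1) = 1$. Suppose instead that $J(1) \ge 2$. The letters $\ell$ and $q$ will denote primes.

\step{1} We show that whenever $J(d) \ge 2$,
\begin{equation}\label{eq:links}
\frac{T}{4}\, J(d) \le L \sum_{\ell \nmid d} J(d\ell) + \sum_{\ell \mid d} J(d/\ell)\, \frac{\log \ell}{\ell - 1}.
\end{equation}

Choose a multiple $m$ of $d$ with $\nu := \nu(m) = J(d)$, and write $f = \Phi_m^{\nu} f_1$. The vector $y = (f/\Phi_m)(\gamma)z \in \Lambda'$ is nonzero and is killed by $\Phi_m(\gamma)$. For a primitive $m$th root of unity $\zeta$, its component in the generalized $\zeta$-eigenspace is
$$
y_\zeta = f_1(\zeta)\, \Phi_m'(\zeta)^{\nu - 1} X^{\nu - 1} z_\zeta.
$$
The lattice $\Z[\gamma]y$ has rank $\varphi(m)$ and covolume $|\operatorname{disc}\Phi_m|^{1/2} \prod_\zeta \|y_\zeta\|$. Moreover $\prod_\zeta |\Phi'_m(\zeta)| = |\operatorname{disc}\Phi_m| \le m^{\varphi(m)}$. Minkowski's theorem gives
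$$
\frac13 \le \sqrt{\varphi(m)}\, \sqrt m\, \big(me^{-T}\big)^{\nu-1}\, |\Res(\Phi_m, f_1)|^{1/\varphi(m)}.
$$
Since $\nu \ge 2$, it follows that
\begin{equation}\label{eq:res}
\sum_{m' \ne m} \nu(m')\, \frac{\log|\Res(\Phi_m, \Phi_{m'})|}{\varphi(m)} \ge (\nu - 1)T - \nu L - \log 3 \ge \frac{T}{3}\,J(d).
\end{equation}

The resultant of $\Phi_m$ and $\Phi_{m'}$ is $\pm \ell^{\varphi(\min(m,m'))}$ if $m/m'$ is a positive or negative power of a prime $\ell$, and is $\pm1$ otherwise \cite{Apo70}. So the nonzero terms on the left of \eqref{eq:res} are of three kinds.
\begin{enumerate}
\item Terms with $m' = m\ell^i$ equal $\nu(m')\log\ell$, and $\ell^i \le R$. For a fixed $\ell \nmid d$ they sum to at most $L\,J(d\ell)$. Over all $\ell \mid d$ they sum to at most $2L^2 J(d)$.
\item Terms with $m' = m/\ell^i$ and $d \mid m'$ sum to at most $J(d)\log m \le L\,J(d)$.
\item For each $\ell \mid d$ there is one $m' = m/\ell^i$ with $d \nmid m'$. It is divisible by $d/\ell$ and prime to $\ell$, so its term is at most $J(d/\ell)\log\ell/(\ell-1)$.
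\end{enumerate}
As $T/3 - 2L^2 - L \ge T/4$, this proves \eqref{eq:links}.

\step{2} Next we find many $d$ with $J(d) = 1$.

Let $S_j$ be the sum of $J(d)$ over the squarefree $d$ with exactly $j$ prime factors, and put $S_{-1} = 0$. Let $S_j'$ be the same sum restricted to $J(d) \ge 2$. We have $S_j = 0$ for $j > 2L$. By Mertens' estimate, $\sum_{\ell \le R} \log\ell/(\ell-1) \le 4L$. Summing \eqref{eq:links} therefore gives
\begin{equation}\label{eq:levels}
\frac T4\, S_j' \le 2L^2 S_{j+1} + 4L\, S_{j-1}.
\end{equation}

Let $k \geq 0$ be the least index with $S_k' \le S_k/2$. Then $k \ge 1$, because $S_0' = S_0 = J(1) > 0$. If $j < k$ and $S_{j-1} \le S_j$, then \eqref{eq:levels} gives $(T/8 - 4L)S_j \le 2L^2S_{j+1}$, and hence $S_{j+1} \ge 2DS_j$. By induction this holds for all $j < k$. The number of squarefree $d$ with $k$ prime factors and $J(d) = 1$ is thus
$$
S_k - S_k' \ge S_k/2 \ge D S_{k-1} > 0.
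$$

\step{3} We choose one such $d$ satisfying
\begin{equation}\label{eq:choice}
q > \frac D3\, J(d/q) \quad \text{for all } q \mid d, \qquad\qquad w(d) \prod_{q \mid d} J(d/q) \le \Big(\frac{6L}{D}\Big)^k.
\end{equation}

Start with the set counted in Step 2, and discard the members that violate the first condition. There are at most $DS_{k-1}/3$ of them. Then repeat the following operation as long as possible: if a squarefree $b$ with $k-1$ prime factors divides at least one and at most $DJ(b)/3$ of the remaining members, discard all of these. Each $b$ is used at most once, so again at most $DS_{k-1}/3$ members are lost.

A nonempty set $\calF$ remains. Let $n(b)$ be the number of its members that are divisible by $b$. By construction,
\begin{equation}\label{eq:degree}
n(d/q) > \frac D3\, J(d/q) \qquad \text{for all } d \in \calF \text{ and } q \mid d.
\end{equation}

Choose $d \in \calF$ uniformly at random, and let $(q_1, \dots, q_k)$ be a uniformly random ordering of its prime factors. Write $\mathsf H$ for Shannon entropy. By the chain rule, and since conditioning does not increase entropy,
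$$
\log(k!\, \#\calF) = \mathsf H(q_1, \dots, q_k) \ge \sum_{i} \mathsf H\big(q_i \mid (q_j)_{j \ne i}\big) = \mathbb E \log \prod_{q \mid d} n(d/q).
$$
On the other hand, each $m \le R$ is divisible by at most $(2L)^k/k!$ members of $\calF$, so $\sum_{d \in \calF} w(d) \le (2L)^k/k!$. By concavity of the logarithm,
$$
\mathbb E \log w(d) \le k\log(2L) - \log(k!\,\#\calF).
$$
Adding the two inequalities, we find $d \in \calF$ with $w(d) \prod_{q \mid d} n(d/q) \le (2L)^k$. Together with \eqref{eq:degree}, this gives \eqref{eq:choice}. We fix this $d$.

\step{4} For each prime $q$, let $\sigma_q$ be the $q$-primary part of the finite order operator $\gamma_s|_V$. We construct polynomials $F_q \in \Z[x]$, for $q \mid d$, such that $(x-1)^{J(d/q)}$ divides $F_q$ and the vector
$$
y = \prod_{q \mid d} F_q(\sigma_q)\, z
$$
satisfies $0 < \|y\| < 1/3$.

Let $V' = \bigoplus_{d \mid m} V_m$. Fix $q \mid d$ and $0 \neq v \in V'$, and put $J = J(d/q) \ge 1$. We claim that there is $F \in (x-1)^J\Z[x]$ such that $F(\sigma_q)$ is invertible on $V'$ and
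\begin{equation}\label{eq:cost}
\|F(\sigma_q)v\|^2 \le 16LJ\,\|v\|^2.
\end{equation}

Let $Q$ be the order of $\sigma_q$, so that $q \le Q \le R$. Put $t = \lceil LJ \rceil + 1 \le 2LJ$. By \eqref{eq:choice} we have $q > 3t$. Choose $a_1, \dots, a_t$ independently and uniformly in $\Z/Q$, and set
$$
G = x^{a_1} + \dots + x^{a_t} \in \Z[x]/(x^Q - 1).
$$
The operator $\sigma_q$ has no eigenvalue $1$ on $V'$, so $\mathbb E\|G(\sigma_q)v\|^2 = t\|v\|^2$. Call a choice \emph{good} if $\|G(\sigma_q)v\|^2 \le 2t\|v\|^2$. The good choices have probability at least $1/2$.

Let $I$ be the ideal generated by $x - 1$. For $j \ge 1$ the group $I^j/I^{j+1}$ is cyclic and killed by $Q$. Since $G - t \in I$, there are at most $R^J$ possibilities for $G$ modulo $I^J$. Hence the good choices in some residue class have probability at least $R^{-J}/2$. The probability that the $a_i$ reduce to a given multiset modulo $q$ is at most
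$$
t!/q^t \le 3^{-t} \le R^{-J}/3.
$$
So there are two good choices $G$ and $G'$ that are congruent modulo $I^J$ and give different multisets modulo $q$. Let $F \in (x-1)^J\Z[x]$ represent $G - G'$. Then $\|F(\sigma_q)v\|^2 \le 8t\|v\|^2$, which gives \eqref{eq:cost}.

Suppose that $F$ vanishes at a root of unity of order $q^i$, with $1 < q^i \le Q$. Then the coefficients of $F$ modulo $x^{q^i} - 1$ are constant on the cosets of the subgroup of order $q$ in $\Z/q^i$. At most $2t < q$ of these coefficients are nonzero, so all of them vanish. The two multisets then agree modulo $q$, which is false. Thus $F(\sigma_q)$ is invertible on $V'$, and the claim follows.

Now apply the claim to the primes dividing $d$ in turn. Start with $v = \sum_{d \mid m} z_m$, and replace $v$ by $F_q(\sigma_q)v$ each time. Because $F_q(1) = 0$, the operator $\prod F_q(\sigma_q)$ kills every $z_m$ with $d \nmid m$. So the resulting vector is $y$. It is nonzero, and by \eqref{eq:choice},
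$$
\|y\|^2 \le w(d)\prod_{q \mid d} 16L\,J(d/q) \le \Big(\frac{96L^2}{D}\Big)^k < \frac19.
$$

\step{5} Finally we show that $y \in \Lambda'$. It suffices to show that $y$ lies in $\Lambda'_\ell = \Lambda' \otimes \Z_\ell$ for every prime $\ell$.

If $q \ne \ell$, then $\sigma_q$ preserves $\Lambda'_\ell$. Indeed, there are positive integers $n_i$ divisible by $\ell^i$ with $\gamma_s^{n_i} = \sigma_q$. Since $\gamma_u^n$ is a polynomial in $n$, the powers $\gamma^{n_i}$ converge $\ell$-adically to $\sigma_q$. This settles the case $\ell \nmid d$.

Suppose that $\ell \mid d$. The vector
$$
z' = \prod_{q \mid d,\ q \ne \ell} F_q(\sigma_q)\, z
$$
lies in $\Lambda'_\ell$, and has components only in those $V_m$ for which $d/\ell$ divides $m$. The operator $\sigma_\ell\gamma_u = \gamma\prod_{q \ne \ell}\sigma_q^{-1}$ preserves $\Lambda'_\ell$. So it is enough to check that $F_\ell(\sigma_\ell\gamma_u) = F_\ell(\sigma_\ell)$ on each of these $V_m$. There are two cases.
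\begin{enumerate}
\item If $\ell \mid m$, then $d \mid m$. Since $J(d) = 1$, we have $\gamma_u = 1$ on $V_m$.
\item If $\ell \nmid m$, then $\sigma_\ell = 1$ and $(\gamma_u - 1)^{J(d/\ell)} = 0$ on $V_m$, so both operators vanish.
\end{enumerate}

Thus $y$ is a nonzero lattice vector of norm less than $1/3$, a contradiction.
\end{proof}

\begin{cor}\label{cor:finite}
Let $S \subset \GL(\Lambda)$ be a symmetric set with $|s| \le (\log 2)/N$ for all $s \in S$. Suppose that $S$ acts irreducibly on $\Lambda \otimes \Q$. Then every $\gamma \in \GL(\Lambda)$ with $|\gamma| \le \exp(-C_1\log^4N)$ has finite order, and $|\gamma^k| \le N^{12}|\gamma|$ for all $k \in \Z$.
\end{cor}

\begin{proof}
Let $z$ be a shortest nonzero vector. The span of the images of $z$ under words of length at most $j$ in $S$ grows strictly with $j$ until it is the whole space. Hence words of length at most $N$ give a spanning set of vectors of norm at most $2\lambda_1$. By Theorem \ref{thm:shortest}, some positive power of $\gamma$ fixes a basis. So $\gamma$ has finite order and $\gamma = \gamma_s$. Now apply Lemma \ref{lem:powers}.
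\end{proof}

\section{Groups generated by almost isometries}\label{sec:groups}

The goal of this section is to prove Theorem \ref{thm:margulis}. We first record the escape lemma in the form we need.

\begin{lemma}\label{lem:escape}
Let $G \subset \GL_N$ be an algebraic group. Let $S$ be a symmetric set that contains $1$ and generates a Zariski dense subgroup of $G$. If a polynomial of degree at most $\Delta$ in the matrix entries does not vanish identically on $G$, then it is nonzero at some word in $S$ of length at most $(N^2+1)^\Delta$.
\end{lemma}

\begin{proof}
The functions on $G$ given by such polynomials form a translation invariant space $E$ of dimension at most $(N^2+1)^\Delta$. Let $E_j \subset E$ consist of those that vanish on $S^j$. A function lies in $E_{j+1}$ if and only if its left translates by $S$ lie in $E_j$. So the chain $E \supset E_0 \supset E_1 \supset \cdots$ decreases strictly until it becomes constant. By density it ends at zero.
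\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:margulis}]
Put $\epsilon = \exp(-C_0\log^4n)$. Let $H$ be the group in question, and suppose that it is not virtually solvable.

\step{1} We reduce to a Zariski dense subgroup of a connected $\Q$-simple group.

Let $\mathfrak h \subset M_n(\Q)$ be the Lie algebra of the Zariski closure of $H$. It is not solvable, so its quotient by the radical is a nonzero sum of at most $n^2$ simple ideals over $\Q$. The group $H$ permutes these by conjugation. Fix one of them, $\fg$, and put $N = \dim\fg$, so that $3 \le N \le n^2$. Let $G = \Aut(\fg)^0$. This is a connected semisimple group with trivial center.

The group $G(\Q)$ has index at most $6N$ in $\Aut(\fg)(\Q)$. Indeed, $\fg$ is absolutely simple over its centroid, a number field of degree at most $N$, and a connected Dynkin diagram has at most six automorphisms. So the elements of $H$ that preserve $\fg$ and act on it through $G(\Q)$ form a subgroup of index at most $6n^4$. This subgroup is generated by words of length at most $12n^4$ in the generators of $H$. Its image $\Gamma \subset G(\Q)$ is Zariski dense.

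The space $\fg$ is a subquotient of $M_n(\Q)$. It inherits a $\Gamma$-invariant lattice $\Lambda$ from $M_n(\Z)$, and a Euclidean norm from the Hilbert--Schmidt norm. For this norm $|\operatorname{Ad}\gamma| \le 2|\gamma|$. Hence $\Gamma$ has a symmetric generating set $S$ containing $1$, with
$$
|s| \le 24n^4\epsilon \qquad \text{for all } s \in S.
$$
A $\Gamma$-invariant rational subspace of $\fg$ is an ideal, so $S$ acts irreducibly.

\step{2} We fix the parameters.

Let $L = \log(2N^2)$, and let $\calP$ be the set of the first $\lceil 8L \rceil$ primes. Put
$$
\Delta = 2\sum_{p \in \calP} p = O(L^3), \qquad \delta_i = (4N^{12})^i\,(N^2+1)^\Delta \cdot 24n^4\epsilon.
$$
For $0 \le i \le \log_2N$ we have $\log(\delta_i/\epsilon) = O(\log^4n)$. We may therefore choose the absolute constant $C_0$ so that Corollary \ref{cor:finite} applies to $S$, and so that $4\delta_i \le \exp(-C_1\log^4N)$ for all these $i$.

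Write $r(a)$ for the rank of $a - 1$ on $\fg$. For $0 \le i \le \log_2N + 1$ we will construct $a_i \in \Gamma$ with
$$
a_i \ne 1, \qquad |a_i| \le \delta_i, \qquad r(a_i) \le 2^{-i}N.
$$
This is absurd once $i > \log_2N$. For $a_0$ we take any nontrivial element of $S$. Suppose that $a = a_i$ has been constructed and that $i \le \log_2N$. By Corollary \ref{cor:finite}, $a$ has finite order.

\step{3} We find a small commutator whose order is divisible by every prime in $\calP$.

Write $[a,x] = axa^{-1}x^{-1}$, and consider the function
$$
\Psi(x) = \prod_{p \in \calP} \big(\tr\,[a,x]^p - \tr\,[a,x]\big)
$$
on $G$. Since $G$ preserves the Killing form, the entries of $x^{-1}$ are linear in those of $x$. So $\Psi$ has degree at most $\Delta$.

To see that $\Psi \ne 0$, choose a maximal compact subgroup $K \subset G(\C)$ containing $a$. It is connected and Zariski dense, and $a$ is not central. So there are $x \in K$ arbitrarily close to $1$ with $[a,x] \ne 1$. The eigenvalues of such a commutator are $e^{i\phi_j}$, with the $\phi_j$ real, small and not all zero. Then $\sum\cos(p\phi_j) < \sum\cos\phi_j$ for every $p \in \calP$, and so $\Psi(x) \ne 0$.

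By Lemma \ref{lem:escape}, there is $x \in \Gamma$ with $|x| \le \delta_0$ and $\Psi(x) \ne 0$. The element $b = [a,x]$ satisfies
$$
|b| \le 4\delta_i, \qquad r(b) \le 2r(a).
$$
It has finite order by Corollary \ref{cor:finite}. If some $p \in \calP$ did not divide this order, then $\tr b^p$ would be a Galois conjugate of the integer $\tr b$, and $\Psi(x)$ would vanish. Hence the $p$-primary part $b_p$ of $b$ is nontrivial for every $p \in \calP$.

\step{4} We pass to a power of $b$.

The number $r(b_p)$ counts the eigenvalues of $b$ whose order is divisible by $p$. By Lemma \ref{lem:powers}, the order of each eigenvalue has at most $2L$ prime factors. Therefore
$$
\sum_{p \in \calP} r(b_p) \le 2L\, r(b) \le 4L\, r(a).
$$
Since $\#\calP \ge 8L$, some $p$ satisfies $r(b_p) \le r(a)/2$. The element $b_p$ is a power of $b$, so it lies in $\Gamma$, and Corollary \ref{cor:finite} gives $|b_p| \le 4N^{12}\delta_i = \delta_{i+1}$. We take $a_{i+1} = b_p$.
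\end{proof}

\section{A vanishing theorem for the height}\label{sec:vanishing}

To prove Theorem \ref{thm:vanishing}, we construct a bounded primitive of $\theta$ on each set of the cover and show that these primitives differ by exact forms.

\subsection{Primitives on Siegel space}
Let $\mathrm{Lag}$ be the compact manifold of Lagrangian subspaces of $\R^{2g}$.

\begin{lemma}\label{lem:primitive}
To each probability measure $\mu$ on $\mathrm{Lag}$ one can attach a real $1$-form $\alpha_\mu$ on $\HH_g$, equivariantly for $\Sp_{2g}(\R)$, such that:
\begin{enumerate}
\item $d\alpha_\mu = \theta$ and $|\alpha_\mu| \le g\,ds$;
\item if a subgroup $H \subset \Sp_{2g}(\R)$ fixes both $\mu$ and $\mu'$, then $\alpha_\mu - \alpha_{\mu'} = df$ for an $H$-invariant function $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fl \in \mathrm{Lag}$ have basis $(x_j, y_j)$, for $1 \le j \le g$. The imaginary part of the Hermitian form underlying \eqref{eq:norm} is the symplectic form, which vanishes on $\fl$. So the Gram determinant of this basis for the Hodge norm is
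$$
\frac{|P_\fl(\tau)|^2}{\det Y}, \qquad \text{where} \quad P_\fl(\tau) = \det(x_1 + \tau y_1, \dots, x_g + \tau y_g).
$$
In particular $P_\fl$ has no zeros on $\HH_g$. Define
$$
\alpha_\fl = d^c\log\frac{|P_\fl|^2}{\det Y} = \frac{1}{2\pi}\, d\arg P_\fl - d^c\log\det Y, \qquad \alpha_\mu = \int \alpha_\fl\; d\mu(\fl).
$$
These forms do not depend on the basis, and they are equivariant. We have $d\alpha_\fl = \theta$, and the bound in (1) follows from \eqref{eq:lipschitz}.

For (2), fix $\tau_0 \in \HH_g$. Along the segment from $\tau_0$ to $\tau$, the function $P_\fl$ is a polynomial of degree at most $g$ with no zeros. Its argument therefore changes by at most $\pi g$. Using the continuous branch of the argument that vanishes at $\tau_0$, put
$$
f(\tau) = \frac{1}{2\pi}\int \arg\frac{P_\fl(\tau)}{P_\fl(\tau_0)}\; d(\mu - \mu')(\fl).
$$
Then $f$ is bounded and $df = \alpha_\mu - \alpha_{\mu'}$. For $\gamma \in H$, the function $f \circ \gamma - f$ is a constant $\kappa$, and so $f \circ \gamma^j - f = j\kappa$ for all $j$. Boundedness forces $\kappa = 0$.
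\end{proof}

\subsection{Gluing the primitives}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
For each component of $W_i \cap U$, choose a component of its preimage in $\widetilde U$. The stabilizer of this lift has virtually solvable, hence amenable, image in $\Sp_{2g}(\R)$. It therefore fixes a probability measure $\mu$ on $\mathrm{Lag}$, and the pullback of $\alpha_\mu$ under the period map descends. We obtain forms $\alpha_i$ on $W_i \cap U$ with
$$
d\alpha_i = \theta, \qquad |\alpha_i| \le g\,ds.
$$

Consider a lift of a component of $W_i \cap W_j \cap U$. There the forms $\alpha_i$ and $\alpha_j$ come from two measures, both fixed by the stabilizer of the lift. By Lemma \ref{lem:primitive}, there are functions $f_{ij} = -f_{ji}$ on $W_i \cap W_j \cap U$ with $\alpha_i - \alpha_j = df_{ij}$.

Let $\{\rho_i\}$ be a smooth partition of unity on $B$ subordinate to the cover, and put $u_i = \sum_{j \ne i}\rho_jf_{ij}$ on $W_i \cap U$. Since there are no triple intersections, on $W_i \cap W_j \cap U$ we have
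$$
u_i - u_j = (\rho_i + \rho_j)f_{ij} = f_{ij}.
$$
So the forms $\alpha_i - du_i$ glue to a form $\beta$ on $U$ with $d\beta = \theta$.

Each puncture has a neighborhood contained in some $W_i$. On a circle in this neighborhood, $\beta$ and $\alpha_i$ have the same integral, and its absolute value is at most $g$ times the length of the circle. By Lemma \ref{lem:circles}, we can exhaust $U$ by compact subsurfaces bounded by such circles, with total length tending to zero. Stokes' theorem gives $\int_U\theta = 0$, and we conclude by \eqref{eq:area}.
\end{proof}

\section{The lower bound}\label{sec:bound}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a = 4\pi h(A) > 0$ be the area of $(U, ds^2)$, and let $c$ be the constant of Theorem \ref{thm:guth}. It suffices to show that
\begin{equation}\label{eq:goal}
\frac32\,(2c+1)\sqrt a > \exp\big(-C_0\log^4(2g)\big).
\end{equation}
Suppose not. We will produce a cover as in Theorem \ref{thm:vanishing}, which contradicts $h(A) > 0$.

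\step{1} We construct the cover.

By Lemma \ref{lem:circles}, there are disjoint closed coordinate discs around the punctures whose boundaries have total $ds$-length less than $\sqrt a$. Let $\Sigma \subset U$ be the complement of their interiors, and let $\pi : U \to \Sigma$ be the radial deformation retraction.

Choose a smooth function $\chi : B \to [0,1]$ with compact support in $U$ and equal to $1$ on $\Sigma$. Fix a conformal metric $ds_0^2$ on $B$. For small $\eta > 0$, the Riemannian metric
$$
d\tilde s^2 = \chi\,ds^2 + \eta\,ds_0^2
$$
gives $B$ area less than $4a$ and gives $\partial\Sigma$ length less than $\sqrt a$. It dominates $ds^2$ on $\Sigma$. From now on lengths refer to $d\tilde s^2$. Theorem \ref{thm:guth} gives a finite open cover $\{W_i\}$ of $B$, with no triple intersections, by sets of diameter less than $2c\sqrt a$.

\step{2} Put $\varrho = (2c+1)\sqrt a$. We show that for $x, y \in W_i \cap U$, the points $\pi(x)$ and $\pi(y)$ are joined by a path in $\Sigma$ of length at most $\varrho$.

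Join $x$ to $y$ by a path in $B$ of length less than $2c\sqrt a$. Each time the path meets one of the closed discs, replace the whole portion up to its last point in that disc by an arc of the boundary circle. If $x$ or $y$ lies in the disc, let this arc begin at $\pi(x)$ or end at $\pi(y)$. Each circle is used at most once, so the length increases by less than $\sqrt a$.

\step{3} We check the condition on the monodromy.

Take a loop in $W_i \cap U$ based at $x$, and retract it to $\Sigma$. We may assume that the result is rectifiable. Cut it into arcs of length at most $\varrho$, and join the endpoints of the arcs to $\pi(x)$ by the paths of Step 2. This writes the loop as a product of loops in $\Sigma$ based at $\pi(x)$, each of length at most $3\varrho$.

Give the first real homology of the fiber over $\pi(x)$ its Hodge norm. By \eqref{eq:lipschitz}, the monodromy $\gamma \in \GL_{2g}(\Z)$ of each of these loops satisfies $|\gamma| \le 3\varrho/2$. Since we assume that \eqref{eq:goal} fails, Theorem \ref{thm:margulis} shows that all such elements lie in one virtually solvable group. So the component of $W_i \cap U$ containing $x$ has virtually solvable monodromy.
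\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:satake}]
The generic point of $Z$ lies in a stratum $A_{g'}$ with $1 \le g' \le g$, and $\lambda$ restricts to the Hodge class of $A_{g'}^*$. The residual gerbe of the moduli stack over this point is a finite gerbe over $\C(Z)$. It is neutral, because the absolute Galois group of $\C(Z)$ is projective. So the point is the moduli point of a principally polarized abelian variety $A$ over $\C(Z)$, which is not isotrivial. On a cover where $A$ has semistable reduction, $\lambda$ pulls back to $\omega_{\calA'}$ \cite[Chapter V]{FC90}. Hence $\lambda \cdot Z = h(A)$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hurwitz}]
The generic fiber descends to a non-isotrivial abelian variety $A$ over $\C(B'/G)$. By definition $h(A) = \deg\omega_{\calA'}/\#G$, and Theorem \ref{thm:main} applies.
\end{proof}

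\begin{thebibliography}{EMO05}

\bibitem[Apo70]{Apo70}
T.~M. Apostol.
\newblock Resultants of cyclotomic polynomials.
\newblock {\em Proc. Amer. Math. Soc.}, 24:457--462, 1970.

\bibitem[BIW10]{BIW10}
M.~Burger, A.~Iozzi, and A.~Wienhard.
\newblock Surface group representations with maximal Toledo invariant.
\newblock {\em Ann. of Math.}, 172:517--566, 2010.

\bibitem[BLS87]{BLS87}
L.~Babai, E.~M. Luks, and \'A.~Seress.
\newblock Permutation groups in NC.
\newblock In {\em Proceedings of the 19th ACM Symposium on Theory of Computing}, pages 409--420, 1987.

\bibitem[Bre11]{Bre11}
E.~Breuillard.
\newblock A height gap theorem for finite subsets of $\GL_d(\overline{\Q})$ and nonamenable subgroups.
\newblock {\em Ann. of Math.}, 174:1057--1110, 2011.

\bibitem[BY17]{BY17}
A.~Biswas and Y.~Yang.
\newblock A diameter bound for finite simple groups of large rank.
\newblock {\em J. Lond. Math. Soc.}, 95:455--474, 2017.

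\bibitem[Dim19]{Dim19}
V.~Dimitrov.
\newblock A proof of the Schinzel--Zassenhaus conjecture on polynomials.
\newblock {\em arXiv:1912.12545}.

\bibitem[Dob78]{Dob78}
E.~Dobrowolski.
\newblock On the maximal modulus of conjugates of an algebraic integer.
\newblock {\em Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.}, 26:291--292, 1978.

\bibitem[DT87]{DT87}
A.~Domic and D.~Toledo.
\newblock The Gromov norm of the Kaehler class of symmetric domains.
\newblock {\em Math. Ann.}, 276:425--432, 1987.

\bibitem[EMO05]{EMO05}
A.~Eskin, S.~Mozes, and H.~Oh.
\newblock On uniform exponential growth for linear groups.
\newblock {\em Invent. Math.}, 160:1--30, 2005.

\bibitem[FC90]{FC90}
G.~Faltings and C.-L. Chai.
\newblock {\em Degeneration of abelian varieties}.
\newblock Springer-Verlag, Berlin, 1990.

\bibitem[FHR22]{FHR22}
M.~Fraczyk, S.~Hurtado, and J.~Raimbault.
\newblock Topological complexity of arithmetic locally symmetric spaces.
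\newblock {\em arXiv:2202.13856}.

\bibitem[FM00]{FM00}
O.~Fujino and S.~Mori.
\newblock A canonical bundle formula.
\newblock {\em J. Differential Geom.}, 56:167--188, 2000.

\bibitem[Gro82]{Gro82}
M.~Gromov.
\newblock Volume and bounded cohomology.
\newblock {\em Publ. Math. IH\'ES}, 56:5--99, 1982.

\bibitem[Gut17]{Gut17}
L.~Guth.
\newblock Volumes of balls in Riemannian manifolds and Uryson width.
\newblock {\em J. Topol. Anal.}, 9:195--219, 2017.

\bibitem[HT02]{HT02}
J.-M. Hwang and W.-K. To.
\newblock Volumes of complex analytic subvarieties of Hermitian symmetric spaces.
\newblock {\em Amer. J. Math.}, 124:1221--1246, 2002.

\bibitem[LT22]{LT22}
X.-L. Liu and S.-L. Tan.
\newblock On the sharp lower bounds of modular invariants and fractional Dehn twist coefficients.
\newblock {\em J. Reine Angew. Math.}, 787:163--195, 2022.

\bibitem[LW26]{LW26}
X.-L. Liu and J.-Y. Wang.
\newblock Sharp lower bounds for modular invariants of fibrations of genus three.
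\newblock {\em arXiv:2612.42681}.

\bibitem[Mum77]{Mum77}
D.~Mumford.
\newblock Hirzebruch's proportionality theorem in the non-compact case.
\newblock {\em Invent. Math.}, 42:239--272, 1977.

\end{thebibliography}

\end{document}
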